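\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Time discretizations of KdV of arbitrary order\\ without loss of derivatives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct explicit time discretizations of the periodic Korteweg--de Vries equation that converge in $H^s$ to any prescribed order for data that are only in $H^s$. This holds in the whole well-posedness range $s\ge-1$. A step on $N$ Fourier modes costs $N$ operations, up to logarithmic factors. We deduce a fully discrete method whose total cost is quasi-linear in $N$.
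\end{abstract}
\maketitle

\section{Introduction}

This paper is about the numerical approximation of the Korteweg--de Vries equation
\begin{equation}\label{KdV}
\partial_tu+\partial_x^3u=-\tfrac12\partial_xu^2,\qquad x\in\T=\mathbb R/2\pi\mathbb Z,
\end{equation}
for data $u_0$ in $H^s_0$, the space of real elements of $H^s(\T)$ with zero mean. The equation defines a continuous flow $S_t$ on $H^s_0$ for $s\ge-1$ \cite{KT} and is ill-posed for $s<-1$ \cite{Mo}. To our knowledge, all the error estimates available for schemes based on the fast Fourier transform (FFT) lose derivatives, and none covers data with $s\le-1/2$. We remove both restrictions, at the price of logarithmic factors in the cost.

We use two schemes, with step size $\tau$, times $t_n=n\tau$ and $u^0=u_0$. Define the Duhamel iterates by
\begin{equation}\label{Aj}
A_1(t,v)=e^{-t\partial_x^3}v,\qquad
A_j(t,v)=-\frac12\sum_{l=1}^{j-1}\int_0^te^{-(t-t')\partial_x^3}\partial_x\big(A_l(t',v)A_{j-l}(t',v)\big)\,dt'.
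\end{equation}
The first scheme is, for a fixed integer $J$,
\begin{equation}\label{schemeA}
u^{n+1}=\sum_{j=1}^JA_j(\tau,u^n).
\end{equation}
For $J=2$ it is the resonance based scheme of Hofmanov\'a and Schratz \cite{HS}.

When $s<-1/2$, the resonant part of $A_3$ is unbounded on $H^s$ and has to be moved into the phases. In the Birkhoff coordinates $Z$, recalled in Section \ref{secB}, the flow is a rotation with conserved frequencies $\omega_k(v)=k^3-|\hat v_k|^2/(6k)+\cdots$:
\begin{equation}\label{rot}
S_tv=R_{t\omega(v)}(v),\qquad R_\alpha=Z^{-1}\circ e^{i\alpha}\circ Z .
\end{equation}
Here $\alpha=(\alpha_k)_{k\in\mathbb Z}$ is a real odd sequence and $e^{i\alpha}$ is the Fourier multiplier with symbol $e^{i\alpha_k}$. For a map $F$ whose Taylor expansion at the origin has homogeneous terms $F_j$, put
\[
\Sigma_JF=\sum_{j=0}^Jc_{J,j}F_j,\qquad\quad
\phi_J(z)=\frac{\artanh(e^{-2/\sqrt J}z)}{\artanh(e^{-2/\sqrt J})},
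\]
where $c_{J,j}\in[0,1]$ is the sum of the Taylor coefficients of degree at most $J$ of $\phi_J^{\,j}$. With $J(\varepsilon)=\lceil|\log\varepsilon|^3\rceil$, the second scheme is
\begin{equation}\label{schemeB}
u^{n+1}=\Sigma_{J(\tau)}R_\alpha(u^n),\qquad \alpha_k=\tau\,\Sigma_{J(\tau/|k|)}\omega_k(u_0)\quad(k\ne0).
\end{equation}
Only the homogeneous terms $R_{\alpha,j}$ and $\omega_{k,j}$ enter, and we give finite recursions for them. The map $Z$ is never evaluated and no eigenvalue problem is solved.

Rousset and Schratz \cite{RS} proved the $L^2$ error bound $\tau^{\min(s/3,1)}$ for three filtered schemes and $u_0\in H^s_0$, $s>0$. Their filter discards the frequencies $|k|>\tau^{-1/3}$, so the exponent $s/3$ can be improved only by changing the scheme. Wu and Zhao \cite{WZ} obtained order one in $H^r$ for $H^{r+1}$ data ($r>1/2$), and order two for $H^{r+3}$ data ($r\geq0$). Li and Wu \cite{LW} reached the $L^2$ bound $\tau^s\log(1/\tau)$ for $0<s\le1$. Cao, Li, Wu and Yao \cite{CLWY} treated $-1/2<s\le0$, with any order below $(1+2s)/(4-4s)$ in $H^{-1/2}$.

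The case $J=3$ of \eqref{schemeA} is Gubinelli's Euler scheme \cite{Gu}. It converges without loss of derivatives for $s>-1/2$, with a proved order of at most $1/2$. The obstacle to using it, or any larger $J$, is the cost: summing $A_j$ directly on $N$ modes takes $N^j$ operations. Integrability has been used to compute periodic KdV solutions in \cite{BNT}, without error bounds, and to design convergent schemes for the Benjamin--Ono and related equations in \cite{ACD}.

We first state the error estimate. Write $s_-=\max(-s,0)$.

\begin{theorem}\label{main}
Let $T>0$, $u_0\in H^s_0$ and $u(t)=S_tu_0$. Assume that either
\begin{enumerate}
\item[(i)] $s\ge-1/2$, $u^n$ is given by \eqref{schemeA}, and $0<p<\frac J2-1-\frac{J+1}3s_-$; or
\item[(ii)] $s\ge-1$, $u^n$ is given by \eqref{schemeB}, and $p>0$ is arbitrary.
\end{enumerate}
Then there are $\tau_0,C>0$ such that for $0<\tau\le\tau_0$
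\begin{equation}\label{final}
\|u^n-u(t_n)\|_{H^s}\le C\tau^p,\qquad 0\le t_n\le T.
\end{equation}
In case (i) the constants depend on $u_0$ only through $\sup_{[0,T]}\|u\|_{H^s}$. In case (ii) they are uniform for $u_0$ in a compact subset of $H^s_0$.
\end{theorem}

For example, $J=5$ gives an order larger than one in $L^2$ for all $L^2$ data. The second theorem, which is the main point of the paper, shows that these schemes can be evaluated quickly. An \emph{operation} is an exact arithmetic operation on complex numbers or an evaluation of an elementary function.

\begin{theorem}\label{cost}
There is an absolute constant $c$ with the following property. Let $v\in H^0_0$ be a trigonometric polynomial of degree at most $N$, let $J\ge1$ and $\tau,\varepsilon\in(0,1]$, and let $\alpha$ be a real odd sequence. Then $A_j(\tau,v)$ and $R_{\alpha,j}(v)$ are trigonometric polynomials of degree at most $jN$. For $j\le J$, all their Fourier coefficients and all the numbers $\omega_{k,j}(v)$, $|k|\le JN$, can be computed with error at most $\varepsilon$ in a total of at most
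\[
N\ell^c\ \text{ operations},\qquad \ell=2+J+\log\frac{N(1+\|v\|_{L^2})}\varepsilon .
\]
\end{theorem}

Estimate \eqref{final} persists if each step and each $\alpha_k$ is computed with an error $O(\tau^{p+1})$. A step of either scheme on $N$ modes therefore costs $O(N\log^c(N/\tau))$ operations, and no relation between $N$ and $\tau$ is needed.

Like the estimates of \cite{HS,LW,WZ}, Theorem \ref{main} concerns the discretization in time only. A step increases the number of modes, and we do not analyse a projection after every step. For a fully discrete method this is not needed. The accuracy of \eqref{schemeB} comes from the number of terms and not from the smallness of the step, so any time can be reached in one step.

\begin{cor}\label{full}
Let $s\ge-1$ and $u_0\in H^s_0$. For all large $N$ and all $t\in\mathbb R$, one can compute from $\Pi_Nu_0$, in $O(N\log^cN)$ operations, a trigonometric polynomial $U_N(t)$ such that
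\begin{equation}\label{full1}
\|U_N(t)-S_t\Pi_Nu_0\|_{H^s}\le C_p(1+|t|)N^{-p}\quad\text{for every }p>0.
\end{equation}
Consequently $U_N\to u$ in $H^s$, uniformly on $[0,T]$, and for $-1\le r<s$
\begin{equation}\label{full2}
\sup_{[0,T]}\|U_N-u\|_{H^r}\le C\begin{cases}N^{r-s}&\text{if $r\ge-1/2$ or $s\ge0$},\\ N^{(1+s)(r-s)}&\text{otherwise}.\end{cases}
\end{equation}
\end{cor}

The exponent $r-s$ is the best possible with $N$ modes, already at $t=0$. In the first case of \eqref{full2} the cost is thus optimal among Fourier methods, up to logarithms. For the same accuracy, the estimates of \cite{RS}, \cite{LW} and \cite{CLWY} require at least about $N^3$, $N$ and $N^{2-2s}$ steps respectively, each on $N$ modes. Our operation counts are asymptotic. The exponent $c$ has not been optimized, and we make no claim about efficiency for moderate $N$. Unlike those works, Theorems \ref{main}(ii) and \ref{cost} depend on complete integrability.

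\medskip
\paragraph*{\bf Outline of the paper.}
Sections \ref{secA} and \ref{secB} contain the estimates on the two expansions, from which Theorem \ref{main} is deduced in Section \ref{secErr}. In Section \ref{secForm} we derive recursions for the terms of the schemes that involve no time integration. They lead to Theorem \ref{cost} and Corollary \ref{full} in Section \ref{secCost}. One ingredient, Lemma \ref{mono}, is proved separately in Section \ref{secMono}.

\medskip
\paragraph*{\bf Notations.}
We expand $v=\sum\hat v_ke^{ikx}$, denote the mean by $\langle v\rangle=\hat v_0$, and use the norm $\|v\|_s^2=\sum_{k\neq0}|k|^{2s}|\hat v_k|^2$ on $H^s_0$. The projection on $|k|\le N$ is $\Pi_N$. The constant implicit in $a\lesssim b$ does not depend on the discretization parameters. The letter $c$ stands for absolute constants.

\section{Estimates of the Duhamel iterates}\label{secA}

We need the Bourgain space estimates of Colliander, Keel, Staffilani, Takaoka and Tao on the large torus $\T_\lambda=\mathbb R/2\pi\lambda\mathbb Z$. The norm of $H^r(\T_\lambda)$ is $\|(1-\partial_x^2)^{r/2}v\|_{L^2(dx)}$.

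\begin{lemma}[{\cite[Lemmas 7.1, 7.2 and Proposition 5]{CKSTT}}]\label{ckstt}
For $\lambda\ge1$ there is a Banach space $Y_\lambda$ of functions on $[0,1]\times\T_\lambda$ with zero spatial mean such that, for every $\epsilon>0$ and uniformly in $\lambda$,
\begin{gather*}
\sup_t\|f(t)\|_{H^{-1/2}}\lesssim\|f\|_{Y_\lambda},\qquad \|e^{-t\partial_x^3}v\|_{Y_\lambda}\lesssim\|v\|_{H^{-1/2}},\\
\Big\|\int_0^te^{-(t-t')\partial_x^3}\partial_x(fg)\,dt'\Big\|_{Y_\lambda}\lesssim_\epsilon\lambda^\epsilon\|f\|_{Y_\lambda}\|g\|_{Y_\lambda}.
\end{gather*}
\end{lemma}

These estimates extend to complex functions by separating real and imaginary parts. Recursion \eqref{Aj} exhibits $A_j(t,\cdot)$ as the diagonal of a $j$-linear operator, which is a sum over at most $4^j$ binary trees.

\begin{proposition}\label{multi}
Let $s\ge-1/2$ and $0<\gamma<\frac12-\frac{s_-}3$. There is $C>0$ such that, for $j\geq1$ and $0\le t\le\delta\le1$,
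\[
\|A_j(t;v_1,\dots,v_j)\|_s\le C^j\delta^{\gamma(j-1)-s_-/3}\prod_{l=1}^j\|v_l\|_s .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{ckstt}, for times in $[0,1]$ the operator $A_j$ has norm at most $C^j\lambda^{\epsilon(j-1)}$ on zero mean functions in $H^{-1/2}(\T_\lambda)$. It commutes with translations, so it satisfies the Leibniz rule for $\partial_x$. The same bound, with a larger $C$, thus holds in $H^{1/2}(\T_\lambda)$. By multilinear complex interpolation it holds in $H^s(\T_\lambda)$ for $|s|\le1/2$.

Let $-1/2\le s\le0$, $\lambda=\delta^{-1/3}$ and $v^\lambda(x)=\lambda^{-2}v(x/\lambda)$. Then
\[
A_j(t;v_1,\dots,v_j)^\lambda=A_j(\lambda^3t;v_1^\lambda,\dots,v_j^\lambda),\qquad
\lambda^{-3/2}\|v\|_s\lesssim\|v^\lambda\|_{H^s(\T_\lambda)}\lesssim\lambda^{-3/2+s_-}\|v\|_s .
\]
Hence the norm of $A_j$ on $\T$ is at most $C^j\lambda^{s_-}\lambda^{-(3/2-s_--\epsilon)(j-1)}$, which is the claim. The case $s>0$ follows from the case $s=0$, again by the Leibniz rule and interpolation.
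\end{proof}

\begin{cor}\label{series}
Let $s\ge-1/2$ and $B\ge1$. There are $\delta,C_1>0$ such that, for $0\le t\le\delta$, the map $S_t$ equals $\sum_jA_j(t,\cdot)$ and is $C_1$-Lipschitz on the ball $\|v\|_s\le B$.
\end{cor}

\begin{proof}
Choose $\delta$ with $C\delta^\gamma B\le1/2$. The series and its differential then converge geometrically on the ball. If $v$ is a trigonometric polynomial of degree $N$, then $A_j(t,v)$ has degree at most $jN$, so the series converges in every Sobolev space. Its sum is a smooth solution of \eqref{KdV}, hence equals $S_tv$. The general case follows by continuity.
\end{proof}

\section{Birkhoff coordinates and summation of Taylor series}\label{secB}

The next theorem collects results of Kappeler and his coauthors \cite{KP,KMT,KST,KT,KM}; see in particular Theorems 1.1 and 1.2 and Section 2.2 of \cite{KM}. We have rescaled the period, and we regard the Birkhoff coordinates, multiplied by a constant times $|k|^{1/2}$, as Fourier coefficients. For $n\ge1$, let $\mathbf e_n$ be the sequence equal to $\pm1$ at $\pm n$ and to $0$ elsewhere.

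\begin{theorem}\label{birk}
There are a map $Z$ and real functions $\omega_k=-\omega_{-k}$ on $H^{-1}_0$ such that \eqref{rot} and the following properties hold.
\begin{enumerate}
\item For each $s\ge-1$, $Z$ is a real analytic diffeomorphism of $H^s_0$, with $Z(0)=0$ and $dZ(0)=\mathrm{Id}$.
\item The map $v\mapsto((\omega_k(v)-k^3)/k)_{k\neq0}$ is real analytic from $H_0^{-1}$ to $\ell^\infty$. The map $v\mapsto(\omega_k(v)-k^3)_k$ is real analytic from $H^{-1/2}_0$ to $\ell^\infty$.
\item The generator of $t\mapsto R_{t\mathbf e_n}$ is a constant multiple of $\partial_x\nabla I_n$, where
\[
I_n=\frac1\pi\oint\frac{\lambda\,\Delta'(\lambda)}{\sqrt{\Delta(\lambda)^2-4}}\,d\lambda .
\]
Here $\Delta$ is the trace of the monodromy matrix of $-y''-\frac16vy=\lambda y$, and the contour encloses only the $n$-th spectral gap.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{unif}
Let $s\ge-1$ and let $\cK\subset H^s_0$ be compact. Then $\cK'=\bigcup_\alpha R_\alpha(\cK)$ is compact. Moreover there is $\delta>0$ such that:
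\begin{itemize}
\item $Z$ and $Z^{-1}$ are Lipschitz on the $\delta$-neighbourhoods of $\cK'$ and $Z(\cK')$ respectively;
\item all the maps $R_\alpha$ extend holomorphically, with a common bound, to the complex $\delta$-neighbourhood of $\cK$.
\end{itemize}
\end{lemma}

\begin{proof}
The map $(\alpha,z)\mapsto e^{i\alpha}z$ is continuous on $\T^{\mathbb N}\times H^s_0$, so $Z(\cK')$ and $\cK'$ are compact. A real analytic map is holomorphic and bounded on a complex neighbourhood of fixed radius of any compact set. By Cauchy's inequalities it is Lipschitz on the neighbourhood of half that radius. Apply this to $Z$ and $Z^{-1}$. The last assertion follows because every $e^{i\alpha}$ is an isometry of the complexified space that preserves $Z(\cK')$.
\end{proof}

The Taylor series at the origin need not converge for large data. The weights $c_{J,j}$ implement the classical method of analytic continuation by a conformal change of variable.

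\begin{proposition}\label{summ}
Let $s\ge-1$ and let $\cK\subset H^s_0$ be compact. There are $\delta,J_0>0$ such that, uniformly for $J\ge J_0$, for $v\in H^s_0$ within distance $\delta$ of $\cK$, and in $\alpha$ and $k$,
\[
\|\Sigma_JR_\alpha(v)-R_\alpha(v)\|_s\lesssim e^{-\sqrt J/2},\qquad
|\Sigma_J\omega_k(v)-\omega_k(v)|\lesssim|k|e^{-\sqrt J/2}.
\]
\end{proposition}

\begin{proof}
Let $f(\rho)$ be $R_\alpha(\rho v)$ or $(\omega_k(\rho v)-k^3)/k$, with Taylor coefficients $f_j$. Apply Lemma \ref{unif} and Theorem \ref{birk}(2) on the compact set $[-1,1]\cK$. For $\delta$ small, $f$ is holomorphic and uniformly bounded on a fixed complex neighbourhood of $[-1,1]$. On the disc $|z|\le e^{1/\sqrt J}$ we have, as $J\to\infty$,
\[
|\phi_J|\le\frac{\artanh e^{-1/\sqrt J}}{\artanh e^{-2/\sqrt J}}\to1,\qquad
|\operatorname{Im}\phi_J|\le\frac{\pi}{4\artanh e^{-2/\sqrt J}}\to0 .
\]
For large $J$, the function $f\circ\phi_J$ is therefore holomorphic and uniformly bounded on this disc. At $z=1$ it equals $f(1)$, and its Taylor polynomial of degree $J$ equals $\sum_{j\le J}c_{J,j}f_j$. By Cauchy's inequalities the difference is $\lesssim\sum_{n>J}e^{-n/\sqrt J}\le\sqrt Je^{-\sqrt J}$. Since $c_{J,0}=1$, the constant $k^3$ is reproduced exactly.
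\end{proof}

\section{Proof of Theorem \ref{main}}\label{secErr}

\subsection{Local errors}
In case (i), let $B=2+\sup_{[0,T]}\|u\|_s$, and choose $\gamma$ in Proposition \ref{multi} so that $\gamma J-s_-/3=p+1$. For $\tau$ small, Corollary \ref{series} gives
\begin{equation}\label{locA}
\|u^{n+1}-S_\tau u^n\|_s\le\sum_{j>J}(CB)^j\tau^{\gamma(j-1)-s_-/3}\lesssim\tau^{p+1}\qquad\text{if }\|u^n\|_s\le B.
\end{equation}

In case (ii) we may assume $p\ge1$. Let $u_0$ lie in a compact set $\cK$, and apply Proposition \ref{summ} to $\cK'$. We have $e^{-\sqrt{J(\varepsilon)}/2}\lesssim_a\varepsilon^a$ for every $a>0$. Hence, if $u^n$ is within distance $\delta$ of $\cK'$,
\begin{equation}\label{locB}
\|u^{n+1}-R_\alpha(u^n)\|_s\lesssim\tau^{p+1},\qquad
|\alpha_k-\tau\omega_k(u_0)|\lesssim\tau|k|(\tau/|k|)^p\le\tau^{p+1}.
\end{equation}
From now on only \eqref{locA} and \eqref{locB} are used. Errors $O(\tau^{p+1})$ in the evaluation of $u^{n+1}\in H^s_0$ and of the real odd sequence $\alpha$ are thus allowed.

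\subsection{Global errors}
In case (i), let $e_n=\|u^n-u(t_n)\|_s$, and assume inductively that $e_l\le1$ for $l<n$. Take $\delta$ from Corollary \ref{series}. For $0<t_n-t_m\le\delta$, write
\[
u^n-u(t_n)=S_{t_n-t_m}u^m-S_{t_n-t_m}u(t_m)+\sum_{l=m}^{n-1}\big(S_{t_n-t_{l+1}}u^{l+1}-S_{t_n-t_{l+1}}S_\tau u^l\big).
\]
The term $l=n-1$ is bounded by \eqref{locA}. For $l\le n-2$ and $\tau$ small, both $u^{l+1}$ and $S_\tau u^l$ lie in the ball of radius $B$. It follows that $e_n\le C_1e_m+C\tau^p$. At most $2T/\delta+1$ applications of this inequality give $e_n\lesssim\tau^p$, which closes the induction.

In case (ii), let $d_n=\|Z(u^n)-e^{in\alpha}Z(u_0)\|_s$. As long as $d_n$ is below a fixed small constant, Lemma \ref{unif} shows that $u^n$ and $R_\alpha(u^n)$ are within distance $Cd_n$ of $\cK'$. Since $e^{i\alpha}$ is an isometry, \eqref{locB} then gives
\[
d_{n+1}\le d_n+\|Z(u^{n+1})-Z(R_\alpha(u^n))\|_s\le d_n+C\tau^{p+1}.
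\]
(Birkhoff coordinates are used in a similar way for the stability of splitting methods in \cite{ACM}.) By induction $d_n\lesssim\tau^p$ for $t_n\le T$. Using Lemma \ref{unif} and \eqref{locB} once more,
\[
\|u^n-u(t_n)\|_s\lesssim d_n+\sup_k|n\alpha_k-t_n\omega_k(u_0)|\,\|Z(u_0)\|_s\lesssim\tau^p .
\]
Theorem \ref{main} is proved.\qed

\section{Explicit recursions for the terms of the schemes}\label{secForm}

In this section we use the unknown $q=-u/6$, for which \eqref{KdV} becomes $q_t=6qq_x-q_{xxx}$. The Riccati and zero curvature identities below are classical. The function $h$ is a multiple of the diagonal Green's function, whose flows are central in \cite{KV}. Proposition \ref{dress} is a version of the Sato--Segal--Wilson construction \cite{SW}, which Kotani \cite{Ko} formulated in terms of Weyl functions. Our observation is that, order by order in the data, the construction reduces to finitely many operations on Laurent series at the integers.

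\subsection{Formal series}
Let $\mathcal G$ be the ring of families $(f_{(k)})_{k\in\mathbb Z}$, where $f_{(k)}$ is a formal Laurent series in $\xi-k$ with finite principal part, and only finitely many $f_{(k)}$ have a pole. Let $\cO$ be the subring of families without poles. We identify a meromorphic function with the family of its expansions, and a sequence with a family of constants.

Let $\cR$ be the space of rational functions of $\xi$ that vanish at infinity and have poles only at integers. Then $\mathcal G=\cR\oplus\cO$, and the projection $\cP$ onto $\cR$ is the sum of the principal parts. We write $\Res f$ for the sum of all residues and $f^*(\xi)=f(-\xi)$. The words even and odd refer to this reflection, which commutes with $\cP$. All operations extend termwise to formal power series in a parameter $\rho$. A subscript $j$ denotes the coefficient of $\rho^j$.

Call $q=\sum_{j\ge1}\rho^jq_j(x)$ \emph{admissible} if each $q_j$ is a complex trigonometric polynomial of degree at most $jN$. Define $w=\sum_{j\ge1}\rho^jw_j$ by
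\begin{equation}\label{ricc}
w_j=(\partial_x+i\xi)^{-1}\Big(q_j-\sum_{0<l<j}w_lw_{j-l}\Big),
\end{equation}
and set
\[
W=W[q]=w|_{x=0},\qquad m=\frac{i\xi}2+w,\qquad V=q-\frac{\xi^2}4,\qquad h=\frac i{m-m^*}=\frac1{\xi-i(w-w^*)} .
\]
The coefficients $w_j$ and $h_j$ are trigonometric polynomials in $x$ of degree at most $jN$. Their Fourier coefficients belong to $\cR$ and have poles only in $|k|\le jN$. Both $m$ and $m^*$ solve $m_x+m^2=V$. Subtracting the two equations gives
\begin{equation}\label{hm}
h_x=(m+m^*)h,\qquad hm-\tfrac12h_x=\tfrac i2 .
\end{equation}
For any $\beta$, a direct computation using $m_x+m^2=V$ shows that
\begin{equation}\label{lenard}
(\partial_x+2m)\partial_x\big(\beta m-\tfrac12\beta_x\big)=\Lambda\beta,\qquad \Lambda\beta:=2V\beta_x+V_x\beta-\tfrac12\beta_{xxx}.
\end{equation}
In particular $\Lambda h=0$.

\subsection{A family of flows}
Let $\theta\in\cO$ be odd. Define
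\[
X_\theta(q)=\tfrac12\partial_x\Res(\xi\theta h),\qquad b=\cP(\theta h),\qquad \beta=\theta h-b .
\]
As $h$ is odd, $b$ and $\beta$ are even. Also $b_0=\cP(\theta/\xi)=0$, and $b=\Res(\xi\theta h)\,\xi^{-2}+O(\xi^{-4})$ at infinity. In the identity $\Lambda\beta=-\Lambda b$, the left side has no poles, while the right side is rational and tends to $X_\theta(q)$ at infinity. Therefore
\begin{equation}\label{XL}
X_\theta(q)=\Lambda\beta .
\end{equation}
From \eqref{ricc} we find $h_1=\sum_k2\hat q_{1,k}e^{ikx}/(\xi(\xi^2-k^2))$. So the linear part of $X_\theta$ is the Fourier multiplier $i\theta(k)$, and the equation
\begin{equation}\label{flow}
\partial_tq=X_\theta(q),\qquad q(0)=-\rho v/6,
\end{equation}
is a triangular system of linear differential equations for the $q_j$. For $v$ as in Theorem \ref{cost} it has a unique admissible solution. The coefficient $q_j$ depends only on the expansions of $\theta$ at $|k|\le jN$.

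\begin{lemma}\label{ident}
If $\theta=\xi^3$, then $X_\theta(q)=6qq_x-q_{xxx}$ and $-6q_j(t)=A_j(t,v)$. If $\theta=\alpha$ is a real odd sequence, then $-6q_j(t)=R_{t\alpha,j}(v)$.
\end{lemma}

\begin{proof}
At infinity $h=\xi^{-1}+2q\xi^{-3}+O(\xi^{-5})$. For $\theta=\xi^3$ this gives $\beta=\xi^2+2q$, and the first assertion follows from \eqref{XL}.

Next we compute the generator of $R_{t\mathbf e_n}$. Let $q$ be, for the moment, a smooth function that is small in $H^1$. Applied to $\rho q$, recursion \eqref{ricc} converges at $\rho=1$, uniformly on $|\xi-n|=1/4$, to a periodic solution of $w_x+i\xi w+w^2=q$. Then $\exp\int_0^xm$ solves $-y''+qy=\frac{\xi^2}4y$ with Floquet multiplier $e^{i\pi\nu}$, where
\begin{equation}\label{nu}
\nu=\xi-2i\langle w\rangle .
\end{equation}
Thus $\Delta=2\cos\pi\nu$. It follows that $I_n$ is a constant multiple of $\oint\xi^2\,d\nu$, hence of $\oint\xi\langle w\rangle\,d\xi$, the integrals being taken over this circle.

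Multiply the linearized equation $(\partial_x+2m)\dot w=\dot q$ by $h$ and use \eqref{hm}. This gives $i\langle\dot w\rangle=\langle h\dot q\rangle$. By Theorem \ref{birk}(3), the generator is therefore a constant multiple of $\partial_x\oint\xi h\,d\xi$. The residues of the odd family $\xi\mathbf e_nh$ at $n$ and $-n$ are equal, so the Taylor series of the generator is a constant multiple of $X_{\mathbf e_n}$. Both have linear part $i\mathbf e_n$, so the constant is $1$.

This proves the second assertion when $\alpha$ has finite support. In general, let $\alpha^{(n)}$ be the truncation of $\alpha$ to $|k|\le n$. By Lemma \ref{unif} and its proof, $R_{t\alpha^{(n)}}(\rho v)\to R_{t\alpha}(\rho v)$ pointwise and boundedly on a small disc in $\rho$. Hence the Taylor coefficients converge. The solution of \eqref{flow} has the same coefficient $q_j$ for $\alpha$ and for $\alpha^{(n)}$ as soon as $n\ge jN$.
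\end{proof}

We now solve \eqref{flow} without integrating in time. Let $E=e^{it\theta/2}\in\cO$, and let $\cD a=(a-a^*)/(i\xi)$, which maps $\cO$ to itself. Let $W=W[q(0)]$. Given a polynomial $P(\xi)$, define $f^P=\sum\rho^jf_j$ by $f_0=P$, $a_0=EP$ and, for $j\ge1$,
\begin{equation}\label{rec1}
g_j=\sum_{l=1}^jW_l\,\cD a_{j-l},\qquad f_j=\cP(E^{-1}g_j),\qquad a_j=Ef_j-g_j .
\end{equation}

\begin{proposition}\label{dress}
The solution of \eqref{flow} satisfies $W[q(t)]=\cP\big(f^{i\xi/2}/f^1\big)$.
\end{proposition}

\begin{proof}
Let $m,b,\beta$ be associated with $q(t)$, and put $\mu=\beta m-\frac12\beta_x$. By \eqref{XL} and \eqref{lenard},
\[
(\partial_x+2m)m_t=q_t=(\partial_x+2m)\mu_x .
\]
The operator $\partial_x+2m=\partial_x+i\xi+O(\rho)$ is injective on our formal series, so $m_t=\mu_x$. From now on everything is evaluated at $x=0$. The series $\psi=\exp\int_0^t\mu$ then satisfies
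\[
\partial_t\begin{pmatrix}\psi\\ m\psi\end{pmatrix}
=\begin{pmatrix}-\frac12\beta_x&\beta\\[2pt] \beta V-\frac12\beta_{xx}&\frac12\beta_x\end{pmatrix}
\begin{pmatrix}\psi\\ m\psi\end{pmatrix},
\qquad \begin{pmatrix}\psi\\ m\psi\end{pmatrix}\Big|_{t=0}=\begin{pmatrix}1\\ \frac{i\xi}2+W\end{pmatrix}.
\]
The entries of this matrix are even elements of $\cO[[\rho]]$, and so are those of its fundamental matrix. Hence $\psi$ and $m\psi$ have the form $Y+(\frac{i\xi}2+W)Y'$ with $Y,Y'\in\cO[[\rho]]$ even. Setting $a=Y+\frac{i\xi}2Y'$, we see that both lie in the $\mathbb C[[\rho]]$-module
\[
\mathcal W=\{a+W\cD a:\ a\in\cO[[\rho]]\}.
\]

On the other hand, \eqref{hm} gives $\mu=\frac i2\theta-(bm-\frac12b_x)$. Since $b_0=0$ and $b=O(\xi^{-2})$, the bracket lies in $\rho\cR[[\rho]]$. Thus $\psi=E\chi$ with $\chi\in1+\rho\cR[[\rho]]$. As $\xi\cR\subset\mathbb C+\cR$, there is $\kappa\in\rho\mathbb C[[\rho]]$ such that
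\[
\eta:=(m-\kappa)\chi\in\tfrac{i\xi}2+\rho\cR[[\rho]] .
\]
Both $E\chi$ and $E\eta$ belong to $\mathcal W$.

Suppose that $f\in P+\rho\cR[[\rho]]$ and $Ef=a+W\cD a\in\mathcal W$. Then $a_0=EP$ and $f_j=E^{-1}a_j+E^{-1}g_j$ for $j\ge1$. Applying $\cP$ yields \eqref{rec1}, so $f=f^P$. Therefore $\chi=f^1$ and $\eta=f^{i\xi/2}$. It remains to apply $\cP$ to $\eta/\chi=\frac{i\xi}2-\kappa+W[q(t)]$.
\end{proof}

\subsection{The monodromy matrix and the frequencies}
For admissible $q$, let $M=\sum\rho^jM_j$ be the matrix that maps $(y,y')(0)$ to $(y,y')(2\pi)$ for the solutions of $y''=Vy$. Each $M_j$ is entire in $\xi$. We denote the entries of $M$ by $M^{ab}$.

Define $\nu$ by \eqref{nu}, and let $\sigma=\sin\pi\nu$. By \eqref{hm}, $m+m^*=\partial_x\log(\xi h)$ has zero mean, so $\nu$ and $\sigma$ are odd. The solutions $\exp\int_0^xm$ and $\exp\int_0^xm^*$ show that $(1,m)$ and $(1,m^*)$, taken at $x=0$, are eigenvectors of $M$ with eigenvalues $e^{\pm i\pi\nu}$. It follows that
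\begin{equation}\label{rec0}
\sigma^2=1-\tfrac14(\tr M)^2,\qquad M^{12}\big(\tfrac{i\xi}2+W\big)=i\sigma+\tfrac12(M^{22}-M^{11}),
\end{equation}
and that $M^{12}=2\sigma h|_{x=0}$. The last identity holds with any base point, so
\begin{equation}\label{entire}
\sigma h\in\cO[[\rho]]\quad\text{for every }x.
\end{equation}
Since $\sigma_0=\sin\pi\xi$ and $M^{12}_0=2\sin(\pi\xi)/\xi$, relations \eqref{rec0} determine $\sigma_j$ and $W_j$ recursively from $M$. Each of them requires one division by $\sin\pi\xi$.

Now take $q=-\rho v/6$. Set $\Omega_0=\xi^3$ and $\tilde g_0=0$, and define
\begin{equation}\label{rec2}
\begin{gathered}
\tilde g_j=\sum_{l=1}^j\sigma_lG_{j-l},\qquad \Omega_j=\cP\tilde g_j\qquad(j\ge1),\\
\tilde\omega_{k,j}=(\Omega_j-\tilde g_j)(k),\qquad G_j=\frac{\Omega_j-\tilde g_j-(\tilde\omega_{k,j})_k}{\sin\pi\xi}\in\cO\qquad(j\ge0).
\end{gathered}
\end{equation}
This is a formal counterpart of the description of finite gap frequencies as periods of an abelian differential.

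\begin{proposition}\label{freq}
For all $k$ and $j$ we have $\omega_{k,j}(v)=\tilde\omega_{k,j}$.
\end{proposition}

\begin{proof}
Let $\tilde\omega=(\tilde\omega_k)_k$, where $\tilde\omega_k=\sum_j\rho^j\tilde\omega_{k,j}$. By induction $G$ is even, while $\Omega$ and $\tilde\omega$ are odd. By construction $\Omega=\tilde\omega+\sigma G$, so \eqref{entire} gives
\[
\Res(\xi\tilde\omega h)=\Res(\xi\Omega h)=\Res(\xi^4h)+\Res\big((\Omega-\xi^3)\xi h\big).
\]
We have $\Omega-\xi^3\in\cR[[\rho]]$, and $\xi h=1+O(\xi^{-2})$ at infinity. The last term thus equals $\Res(\Omega-\xi^3)$ and does not depend on $x$. Hence
\[
X_{\xi^3}(q)=\sum_{n\ge1}\tilde\omega_nX_{\mathbf e_n}(q),
\]
where the sum is finite at each order in $\rho$. By Lemma \ref{ident}, these vector fields are the generators of $S_t$ and $R_{t\mathbf e_n}$ at $\rho v$, written in the unknown $q$. Apply $dZ(\rho v)$ and take the $k$-th Fourier coefficient. This gives the identity of formal series
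\[
\big(\omega_k(\rho v)-\tilde\omega_k\big)\,\widehat{Z(\rho v)}_k=0 .
\]
Since $\widehat{Z(\rho v)}_k=\rho\hat v_k+O(\rho^2)$, the claim follows when $\hat v_k\ne0$. For $k\ne0$, the general case follows by continuity in the space of trigonometric polynomials of degree at most $\max(N,|k|)$. For $k=0$ both sides vanish.
\end{proof}

\section{Proof of Theorem \ref{cost} and Corollary \ref{full}}\label{secCost}

Let $K=JN$ and $L=6J$. We store an element of $\mathcal G$ as the \emph{array} of its Laurent coefficients of orders $-L,\dots,L$ at the integers $|k|\le K$. A quantity is called \emph{moderate} if its modulus is at most $\exp(\ell^c)$. The only approximate computation in the algorithm is the following one.

\begin{lemma}\label{mono}
Let $q$ be admissible, and assume that $q_1,\dots,q_J$ have moderate Fourier coefficients. Then the arrays of $M_1,\dots,M_J$ are moderate. For any moderate $\Gamma\geq1$, they can be computed with error at most $1/\Gamma$ in $N\ell^c$ operations.
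\end{lemma}

\begin{proof}[Proof of Theorem \ref{cost}]
Take $(\theta,t)=(\xi^3,\tau)$ or $(\alpha,1)$. By Lemma \ref{ident}, the assertion on the degrees holds, and we have to compute $q_1(t),\dots,q_J(t)$ and the frequencies. We work modulo $\rho^{J+1}$ and proceed as follows.
\begin{enumerate}
\item[(a)] Compute $M$ for $q(0)$ by Lemma \ref{mono}, and then $\sigma$ and $W$ by \eqref{rec0}.
\item[(b)] Compute the frequencies by \eqref{rec2}, and $W[q(t)]$ by \eqref{rec1} and Proposition \ref{dress}.
\item[(c)] For $j=1,\dots,J$ in turn, apply (a) to $q_{<j}=\sum_{l<j}\rho^lq_l(t)$. Then read off $q_j(t)$ from the identity
\[
W_j[q(t)]-W_j[q_{<j}]=\sum_{|k|\le jN}\frac{\hat q_{j,k}(t)}{i(\xi+k)},
\]
which follows from \eqref{ricc}.
\end{enumerate}

\emph{Truncation.} The recursions \eqref{rec0}, \eqref{rec1} and \eqref{rec2}, together with the recursion for the quotient $f^{i\xi/2}/f^1$, have a common structure. Call a coefficient of $\rho^j$ a quantity of level $j$, and count $\cD a_j$ among these. The quantities of level $j\ge1$ are obtained from $M_j$, and from sums of products of two quantities of levels $l$ and $j-l$ with $0<l<j$, by a bounded number of linear operations. These operations are:
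\begin{itemize}
\item multiplication by an explicit element of $\cO$ of level zero, such as $E^{\pm1}$, $\cD a_0$ or $G_0$;
\item reflection, extraction of the constant terms, and $\cP$;
\item division by $\xi$ or $\sin\pi\xi$, at most three times in succession at a given level.
\end{itemize}
All poles lie in $|k|\le K$. If two series have poles of order at most $a$ and $a'$ and are known up to orders $L-a$ and $L-a'$, then their product is known up to order $L-a-a'$. By induction, a quantity of level $j$ has poles of order at most $3(2j-1)$, and computation with arrays gives it correctly up to order $L-3(2j-1)\ge0$. So the principal parts and constant terms, which are all we need, are exact if the arrays of $M$ are exact.

\emph{Cost.} Apart from $\cP$, every operation acts separately at each pair $\pm k$ and costs $N\ell^c$. Suppose that $\cP f=\sum_{k',a}z_{k',a}(\xi-k')^{-a}$. For $n\ge0$, the coefficient of $(\xi-k)^n$ in $\cP f$ is
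\[
\sum_{a=1}^L\binom{-a}{n}\sum_{k'\ne k}\frac{z_{k',a}}{(k-k')^{a+n}} .
\]
The inner sums are discrete convolutions, so $\cP$ takes $O(L^2)$ FFTs of length $O(K)$. The algorithm uses $O(J^3)$ operations on arrays and $J+1$ calls to Lemma \ref{mono}. Its cost is therefore $N\ell^c$, provided that $\Gamma$ can be chosen moderate.

\emph{Propagation of errors.} We have $\|q_j(t)\|_{L^2}\le(C\|v\|_{L^2})^j$ with an absolute constant $C$. For $\theta=\xi^3$ this follows from Proposition \ref{multi}. For $\theta=\alpha$ it follows from Lemma \ref{unif} with $\cK=\{0\}$ and Cauchy's inequalities. So, in the exact computation, all the inputs and outputs of Lemma \ref{mono} have a common moderate bound.

The linear operations above have norm at most $(2K)^{cJ}$ for the maximum norm on arrays. For multiplication by $e^{\pm i\tau\xi^3/2}$, use Cauchy's inequalities on discs of radius $(2K)^{-2}$. The largest modulus $x_j$ of an entry of level $j$ thus satisfies
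\[
x_j\le\Gamma_0\Big(1+\sum_{0<l<j}x_lx_{j-l}\Big)
\]
for some moderate $\Gamma_0\ge1$. By induction $x_j\le(J\Gamma_0)^{2j-1}$, which is moderate.

Finally, the algorithm is a composition of $O(J^3)$ maps. Each is either a polynomial map of degree at most two with moderate coefficients, or the polynomial map $q\mapsto(M_j)_{j\le J}$. On the unit ball around its exact input, each has a Lipschitz constant at most $\exp(\ell^c)$, with one and the same $c$. For the last map this follows from Lemma \ref{mono} and Cauchy's inequalities. The errors $1/\Gamma$ are therefore amplified by at most $\exp(CJ^3\ell^c)$, and a moderate $\Gamma$ makes all the resulting errors smaller than $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{full}]
Let $v=\Pi_Nu_0$ and $J=J(1/N)$, and set
\[
U_N(t)=\Sigma_JR_\alpha(v),\qquad \alpha_k=t\,\Sigma_J\omega_k(v)\quad\text{for }|k|\le JN .
\]
By Lemma \ref{ident}, the other $\alpha_k$ do not affect $U_N(t)$. For the analysis we take them equal to $t\omega_k(v)$. The set $\cK=\{u_0\}\cup\{\Pi_Nu_0:N\geq1\}$ is compact, so Proposition \ref{summ} and Lemma \ref{unif} give
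\[
\|U_N(t)-S_tv\|_s\lesssim e^{-\sqrt J/2}+\sup_k|\alpha_k-t\omega_k(v)|\lesssim(1+|t|JN)e^{-\sqrt J/2}.
\]
This implies \eqref{full1}.

To compute $U_N(t)$, apply Theorem \ref{cost} with $\varepsilon=e^{-\sqrt J}$. We first compute the frequencies for $k>0$ and keep their real parts, and we then compute the $R_{\alpha,j}(v)$. These additional errors do not affect \eqref{full1}. Since $\|v\|_0\le N\|u_0\|_{-1}$, we have $\ell\lesssim\log^3N$. The weights $c_{J,j}$ cost a power of $J$.

Convergence in $H^s$ follows from the continuity of the flow. For \eqref{full2}, Lemma \ref{unif} in $H^r_0$ gives, for $0\le t\le T$,
\[
\|S_tv-S_tu_0\|_r\lesssim N^{r-s}+\sup_{k\neq0}|k|^{r-s}\min\big(1,|\omega_k(v)-\omega_k(u_0)|\big).
\]
By Theorem \ref{birk}(2), the difference of the frequencies is $O(N^{-1/2-s})$ when $s\ge-1/2$. This settles the case $r\ge-1/2$. In all cases the difference is $O(|k|N^{-1-s})$, so the supremum is $O(N^{-(1+s)\min(1,s-r)})$. This gives the two remaining bounds.
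\end{proof}

\section{Proof of Lemma \ref{mono}}\label{secMono}

We multiply local transfer matrices along a binary tree, as in the fast nonlinear Fourier transform of Wahls and Poor \cite{WP}. The product is evaluated off the grid by Taylor expansion, as in \cite{AD}.

Discard the $q_j$ with $j>J$. Replacing $\rho$ by $\rho/B$ multiplies $q_j$ and $M_j$ by $B^{-j}$. With $B$ moderate, we may thus assume that $\sum_{j,k}|\hat q_{j,k}|\le1$. Throughout, $\rho$ and $\xi$ are complex numbers with
\begin{equation}\label{dom}
|\rho|\le1,\qquad \operatorname{dist}(\xi,[-2K,2K])\le1 .
\end{equation}
We use the unknown $(y,y'/K)$, which changes the entries of $M$ by factors of at most $K$. The equation $y''=Vy$ becomes a system with matrix $\left(\begin{smallmatrix}0&K\\ V/K&0\end{smallmatrix}\right)$. Since $|q|\le e$ for $|\operatorname{Im}x|\le1/K$, this matrix is $O(K)$ in that strip.

\subsection*{Bounds}
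For real $x$, write $y''=Vy$ as a Volterra equation with kernel $\frac2\xi\sin\frac{\xi(x-x')}2\,q(x')$. On $[0,2\pi]^2$ this kernel is $O(1)$, and its $x$-derivative is also $O(1)$. By Gronwall's lemma, the transfer matrix between any two points of $[0,2\pi]$ is $O(K)$. Cauchy's inequalities on $|\rho|=1$, $|\xi-k|=1$ give the first assertion of the lemma.

\subsection*{Approximation}
Divide $[0,2\pi]$ into $16K$ equal intervals $[x_a,x_{a+1}]$. Their length is less than $1/(2K)$. The transfer matrix from $x_a$ to $x$ is holomorphic and $O(1)$ for $|x-x_a|\le1/K$. Its Taylor polynomial of degree $d$ in $x-x_a$, evaluated at $x_{a+1}$, therefore has an error $O(2^{-d})$. This approximation is a polynomial in $\rho$ and $\xi$, of degree at most $2d$ in $\xi$.

Let $\widetilde M$ be the ordered product of the $16K$ approximations, and expand it in the local errors. A term with $l$ errors contains $l+1$ exact transfer matrices. Hence, if $2^d$ exceeds a large multiple of $K^2$,
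\[
|\widetilde M-M|\le\sum_{l\ge1}(16K)^l(CK)^{l+1}(C2^{-d})^l\lesssim K^32^{-d}
\]
on the set \eqref{dom}. By Cauchy's inequalities, the arrays of $\widetilde M_j-M_j$ satisfy the same bound.

\subsection*{Computation}
The derivatives of order at most $d$ of $q_1,\dots,q_J$ at all the points $x_a$ are given by $O(Jd)$ FFTs. From them, the power series recursion for the linear system yields each local factor modulo $\rho^{J+1}$ in $(Jd)^c$ operations.

Substitute $\xi=2K\sin\vartheta$, so that the factors become trigonometric polynomials in $\vartheta$ of degree at most $2d$. Multiply them in adjacent pairs by FFT, modulo $\rho^{J+1}$, and repeat until one matrix remains. There are $O(\log2K)$ rounds. Each costs $O(J^2D\log D)$ operations, where $D=32dK$. We obtain the $\widetilde M_j$ as trigonometric polynomials in $\vartheta$ of degree at most $D$, which are $O(K)$ for real $\vartheta$.

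With $O(J(L+d))$ more FFTs, compute their derivatives of order at most $L+d$ on a uniform grid of $8D$ points. Every real point is within $1/(2D)$ of the grid. By Bernstein's inequality, Taylor's formula with $d$ terms then gives the derivatives of order at most $L$ at the points $\arcsin(k/2K)$, $|k|\le K$, with error $O(KD^L2^{-d})$.

Composition with the Taylor series of $\arcsin(\xi/2K)$ at $\xi=k$ produces the arrays of the $\widetilde M_j$. This function is uniformly bounded on $|\xi-k|<1$, so the composition multiplies the errors by at most a moderate factor that does not depend on $d$. Taking for $d$ a sufficiently large fixed power of $\ell$ brings the total error below $1/\Gamma$. The number of operations is at most $K(Jd\log2K)^c$, which is of the form $N\ell^c$.\qed

\end{document}
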